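\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\D}{\mathrm D}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Integrating with Soft Barriers:\\ Polytope Volume and Gaussian Measure without Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
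Let $\PP\subseteq\R^n$ be defined by $m$ linear inequalities, let $\gamma$ be the standard Gaussian measure, and let $\Delta=1+\log(1/\gamma(\PP))$. We give a deterministic algorithm that computes $\gamma(\PP)$ within a factor $1\pm\epsilon$ in time $\exp(\tilde O(\Delta^{2/3}))$, where $m$, $n$ and $1/\epsilon$ enter the exponent only through logarithms. In particular, the Gaussian measure of any polytope can be computed to additive error $\epsilon$ in deterministic time $\exp(\polylog(mn/\epsilon))$. Earlier algorithms were exponential in a power of $m$ or of $1/\epsilon$. At the other extreme, the volume of any polytope can be computed within a factor $1\pm\epsilon$ in deterministic time $\exp(\tilde O(n^{2/3}))$, which is impossible for bodies given by an oracle. The proof has three parts. We show that infinity-norm self-concordance of all orders lets Langevin dynamics run on noise of limited independence. We write the indicator of a polytope as a short sum of smooth log-concave functions. To bound the length of this sum, we prove a dimension-free reverse isoperimetric inequality for polytopes of small Gaussian measure.
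\end{abstract}

\tableofcontents

\section{Introduction}

Every known polynomial-time approximation scheme for the volume of a general polytope runs a Markov chain. If the body is given by a membership oracle, randomness is necessary: a deterministic algorithm needs exponentially many queries \cite{Elekes,BF87,BF88}. This lower bound says nothing about a polytope whose inequalities are written down. Whether the inequalities can substitute for randomness is a long-standing question; see \cite{BR,GS,NS,Gunluk} for recent discussions.

We show that they can, at subexponential cost. For a polytope with $m$ facets in $\R^n$, we approximate the volume to relative error $\epsilon$ in deterministic time $\exp(n^{2/3}\polylog(m/\epsilon))$. This is a special case of a result for the Gaussian measure $\gamma$, in which $\log(1/\gamma(\PP))$ takes the place of the dimension. That result gives a quasi-polynomial algorithm whenever $\gamma(\PP)$ is at least inverse quasi-polynomial. We do not obtain a polynomial or quasi-polynomial bound for the volume.

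\subsection{Background and Related Work}

Exact volume computation is \#P-hard \cite{DF88}. The randomized scheme of Dyer, Frieze and Kannan \cite{DFK} uses only an oracle, but later algorithms exploit the inequalities through a barrier function. Lee and Vempala \cite{LV18} used Riemannian Hamiltonian Monte Carlo with the log barrier to estimate the volume in $\tilde O(mn^{2/3}/\epsilon^2)$ steps. Gatmiry, Kelner and Vempala \cite{GKV} obtained $\tilde O(m^{1/3}n^{4/3}/\epsilon^2)$ steps with a barrier based on Lewis weights. More recent samplers appear in \cite{CK,GSTY}.

Our starting point is an observation of \cite{GKV}. The derivatives of their metric are controlled by the largest relative change of a slack, and a Gaussian direction is small in this infinity norm. A direction with limited independence is just as small, because only $m$ linear forms are involved. This suggests that barrier methods need little randomness.

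Published deterministic guarantees for general polytopes are exponential either in time or in error (Table~\ref{tab}). The ellipsoid method gives a factor $n^{O(n)}$ \cite{GLS}. Dadush and Vempala \cite{DV} and Dadush \cite{Dadush} obtain $(1+\epsilon)^n$ in exponential time. Barvinok and Rudelson \cite{BR} obtain $2^{O(m-n)}$ in polynomial time. Better results are known for special families, including cubes cut by a bounded number of constraints \cite{AK,Gunluk}, restricted independent set polytopes \cite{GS}, Kostka polytopes \cite{NS} and perturbed cross-polytopes \cite{Barvinok}.

The Gaussian measure of a polytope has been studied in pseudorandomness, with additive error. Harsha, Klivans and Meka \cite{HKM} obtained a quasi-polynomial dependence on $m$. Their result was improved by Chattopadhyay, De and Servedio \cite{CDS}, and extended to all polytopes over the Boolean cube by O'Donnell, Servedio and Tan \cite{OST}. The resulting algorithms are exponential in a power of $1/\epsilon$. The generator of Gopalan, O'Donnell, Wu and Zuckerman \cite{GOWZ} gives a running time quasi-polynomial in $1/\epsilon$ but exponential in $m$. We know of no earlier algorithm that is quasi-polynomial in both.

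\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Quantity & Reference & Error & Time\\
\hline\hline
Volume & \cite{GLS} & factor $n^{O(n)}$ & polynomial\\
 & \cite{Lawrence} & exact & $m^{O(n)}$\\
 & \cite{DV,Dadush} & factor $(1+\epsilon)^n$ & $(1/\epsilon)^{O(n)}$\\
 & \cite{BR} & factor $2^{O(m-n)}$ & polynomial\\
 & This paper & factor $1+\epsilon$ & $\exp(n^{2/3}\polylog(m/\epsilon))$\\
\hline
Gaussian measure & \cite{GOWZ} & additive $\epsilon$ & $\exp(m\,\polylog(mn/\epsilon))$\\
 & \cite{CDS} & additive $\epsilon$ & $\exp(\poly(\log m,1/\epsilon))$\\
 & This paper & additive $\epsilon$ & $\exp(\polylog(mn/\epsilon))$\\
\hline
\end{tabular}
\caption{Deterministic algorithms for general polytopes. Factors polynomial in the input length are omitted.}\label{tab}
\end{table}

\subsection{Background on Langevin Dynamics}

For a smooth convex $V:\R^n\to\R$, the Langevin diffusion started at $x$ is
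\begin{equation}\label{eq:langevin}
dX^x_t=-\nabla V(X^x_t)\,dt+\sqrt2\,dB_t,\qquad X_0^x=x.
\end{equation}
Its stationary distribution is $\pi\propto e^{-V}$. We always drive different starting points by the same Brownian motion. The Euler discretization with step $h$ is
\begin{equation}\label{eq:euler}
x_{t+1}=x_t-h\nabla V(x_t)+\sqrt{2h}\,g_t,\qquad g_t\sim\mathcal N(0,I).
\end{equation}
If $h\nabla^2V\preceq I$, each step is a $1$-Lipschitz function of $x_t$. Errors made along a path therefore add up without being amplified. Our algorithm replaces the noise in \eqref{eq:euler} by a distribution of small support and enumerates that support.

\subsection{Results}

Inputs are rational, and running times count bit operations up to a factor polynomial in the input length. Throughout, $0<\epsilon<1/2$.

\begin{theorem}[Gaussian measure]\label{thm:main}
Let $\PP=\{x\in\R^n:Ax\ge b\}$ have $m$ inequalities and nonempty interior, and let $\Delta=1+\log(1/\gamma(\PP))$. A deterministic algorithm computes $\gamma(\PP)$ within a factor $1\pm\epsilon$ in time
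\[
\exp\big(\Delta^{2/3}\,\polylog(mn\Delta/\epsilon)\big).
\]
The algorithm need not be given $\Delta$.
\end{theorem}

\begin{corollary}[Additive error]\label{cor:additive}
The Gaussian measure of any intersection of $m$ halfspaces in $\R^n$ can be computed to additive error $\epsilon$ in deterministic time $\exp(\polylog(mn/\epsilon))$.
\end{corollary}

\begin{corollary}[Volume]\label{cor:volume}
The volume of a bounded polytope with $m$ inequalities in $\R^n$ can be computed within a factor $1\pm\epsilon$ in deterministic time $\exp(n^{2/3}\polylog(m/\epsilon))$.
\end{corollary}

For example, applying Corollary~\ref{cor:volume} to the order polytope \cite{Stanley} approximates the number of linear extensions of an $n$-element poset in deterministic time $\exp(n^{2/3}\polylog(n/\epsilon))$.

The proof rests on two further theorems. The first concerns smooth substitutes for a polytope. Let $\phi(t)=\log(1+e^t)$.

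\begin{definition}[Soft barrier]\label{def:soft}
A \emph{soft barrier} is a function
\[
V(x)=Q(x)+\sum_{j=1}^J w_j\,\phi(\ell_j(x)),
\]
where $Q\ge0$ is a convex quadratic, $w_j>0$, and each $\ell_j$ is affine. Its \emph{core} is the set $\{V\le\inf V+10n\}$. It has \emph{size} $N\ge2$ if $n$, $J$, the $w_j$ and all coefficients of $Q$ and of the $\ell_j$ are at most $N$ in absolute value, and the core lies in the ball $B(0,N)$. It has \emph{sharpness} $M\ge1$ if each $\ell_j$ varies by at most $M$ on the core.
\end{definition}

\begin{theorem}[Integrating a soft barrier]\label{thm:soft}
Given a soft barrier $V$ of size $N$ and sharpness $M$, a deterministic algorithm computes $\log\int e^{-V}$ and the mean of $\pi\propto e^{-V}$, both to additive error $1/N$, in time $\exp(O(M^2\log^7N))$.
\end{theorem}

The second says that the Gaussian measure of a polytope cannot grow quickly under dilation.

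\begin{theorem}[Reverse isoperimetry]\label{thm:iso}
Let $\QQ$ be an intersection of $m$ halfspaces with $\gamma(\QQ)=e^{-\Delta}>0$, and let $c\in\QQ$. Then
\[
\frac{d}{dt}\Big|_{t=1}\log\gamma\big(c+t(\QQ-c)\big)\le C\log(2m)\,\big(1+\Delta+|c|^2\big)
\]
for a universal constant $C$.
\end{theorem}

Nazarov proved that the Gaussian surface area of $\QQ$ is $O(\sqrt{\log m})$ (see \cite{KOS}), and De, Nadimpalli and Servedio \cite{DNS} bounded the derivative of the measure under dilation by $O(\log m)$. Dividing such bounds by $\gamma(\QQ)$ costs a factor $e^{\Delta}$. We need the linear dependence on $\Delta$.

\subsection{Technical overview}

\paragraph{Limited independence.}
We cut the noise in \eqref{eq:euler} into blocks of duration about $M^{-2}$. Changing one block typically moves every $\ell_j$ by much less than $1$, at all later times. We show that the rest of the path is then close to a polynomial of logarithmic degree in that block. This polynomial nearly satisfies the recursion \eqref{eq:euler}, and low moments of the block certify that it does. It therefore also approximates the path when the block is drawn from any distribution with the same low moments. Replacing Gaussian noise one small piece at a time is an idea from pseudorandomness \cite{Kane,CHHL} and from cubature on Wiener space \cite{LyV}. Our estimates for it lose only logarithms in the weights $w_j$ and in the number of steps.

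\paragraph{Starting points.}
We can afford to run the dynamics only for polylogarithmic time. From a typical starting point this is enough, by Klartag's bound for the KLS conjecture \cite{Klartag}. We find such a point deterministically by following a Gaussian cooling schedule \cite{CV}. At each stage we choose an endpoint whose future agrees with the futures of most other endpoints.

\paragraph{From a polytope to soft barriers.}
Replacing each facet by a soft wall of relative width $\delta$ gives sharpness about $1/\delta$, but changes the measure by a factor as large as $\exp(\tilde O(\delta\Delta))$. To correct this, we move the walls inward in small steps. The mass removed by a step is kept, and is split according to the facet responsible and the value of its slack. We call this \emph{pinning} the facet. Pinning may force other slacks to be small, and their walls are then rebuilt at a finer scale. The result is a decision tree, in the spirit of a switching lemma \cite{Hastad}, in which every node is a soft barrier.

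\paragraph{Counting pins.}
Far more than $\delta\Delta$ facets may be close to a typical point, so we cannot count them one by one. Instead, integration by parts and Theorem~\ref{thm:iso} bound the total rate of pinning at every node. Only $\tilde O(\delta\Delta)$ pins are then needed. The tree has $\exp(\tilde O(\delta\Delta))$ nodes, each costing $\exp(\tilde O(\delta^{-2}))$, and we take $\delta\approx\Delta^{-1/3}$.

\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} lists the known results that we use. Section~\ref{sec:sc} analyzes Langevin paths under limited independence. Section~\ref{sec:tree} derives Theorem~\ref{thm:main} and its corollaries from Theorems~\ref{thm:soft} and~\ref{thm:iso}. These two theorems are proved in Sections~\ref{sec:stability} and~\ref{sec:iso}. Appendix~\ref{app} treats cubature, discretization and finite precision.

\section{Preliminaries}\label{sec:prelim}

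We write $C$ for universal constants that may change from line to line. We use $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor, and $\|\cdot\|$ for the operator norm. The restriction of $\gamma$ to $\QQ$, normalized to be a probability measure, is $\gamma_\QQ$. Expectation under it is $\E_\QQ$.

\subsection{Log-concave distributions}

\begin{lemma}[{\cite[Section 5]{LV07}}]\label{lem:1d}
Let $\zeta$ be a real log-concave random variable with standard deviation $\sigma$. Its density is at most $1/\sigma$. Moreover $\Pr[\zeta\le\E\zeta]\ge1/e$ and $\Pr[|\zeta-\E\zeta|\ge t\sigma]\le e^{1-t}$.
\end{lemma}

Thus if an interval of length $l$ has probability $p$, then $\sigma\le l/p$. We will also use the following consequence, for $u>0$:
\begin{equation}\label{eq:tail}
\E\zeta\le4u\ \text{ and }\ \Pr[\zeta<-u]\le0.1\quad\Longrightarrow\quad\Pr[\zeta\ge tu]\le e^{2-t/20}.
\end{equation}
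Indeed, $[-u,4u]$ has probability at least $1/4$, so $\sigma\le20u$.

\begin{lemma}\label{lem:virial}
Let $V$ be smooth and convex with $e^{-V}$ integrable, and let $\pi\propto e^{-V}$. For every $z\in\R^n$ and $t\ge0$,
\[
\E_\pi\ip{x-z}{\nabla V}=n,\qquad \E_\pi V\le\min V+n,\qquad \pi(V\ge\min V+t)\le2^ne^{-t/2}.
\]
\end{lemma}
\begin{proof}
The first claim is integration by parts. The second follows by convexity, taking $z$ to be a minimizer. For this $z$ we also have $V((x+z)/2)\le(V(x)+V(z))/2$. Integrating gives $\E_\pi e^{(V-\min V)/2}\le2^n$, and Markov's inequality gives the third claim.
\end{proof}

\begin{theorem}[Klartag \cite{Klartag}]\label{thm:kls}
Every log-concave distribution $\pi$ on $\R^n$ satisfies $\Var_\pi f\le C_P\,\E_\pi|\nabla f|^2$ for all smooth $f$, with $C_P\le C\log(2n)\|\Cov\,\pi\|$.
\end{theorem}

The logarithm has since been removed \cite{BKL}, but we do not need this.

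\subsection{Langevin dynamics}

\begin{lemma}\label{lem:langevin}
Let $V$ be smooth and convex with bounded Hessian. The diffusion \eqref{eq:langevin} has the following properties, for every measurable set $A$.
\begin{enumerate}
\item $|X_T^x-X_T^y|\le|x-y|$.
\item If $\Pr[X_T^x\in A]\ge1/2$, then $\Pr[\mathrm{dist}(X_T^x,A)>r]\le e^{-r^2/(4T)}$.
\item $\Pr[X_T^x\in A]^2\le\Pr[X_T^y\in A]\,e^{|x-y|^2/(2T)}$.
\end{enumerate}
\end{lemma}

The first property is monotonicity of $\nabla V$. The same monotonicity makes $X_T^x$ a $\sqrt{2T}$-Lipschitz function of the Brownian path in the Cameron--Martin norm, so the second is Gaussian concentration. The third is Wang's Harnack inequality \cite{Wang}; see \cite[Theorem 5.6.1]{BGL}.

\subsection{Hermite expansions and cubature}

For a smooth $f\in L^2(\gamma)$ with bounded derivatives, let $f_r$ be its Hermite component of degree $r$, and let $f_{<k}=\sum_{r<k}f_r$. The Hermite expansion and hypercontractivity \cite[Chapter 11]{ODonnell} give
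\begin{equation}\label{eq:hermite}
\|f_r\|_2\le\|f-f_{<r}\|_2\le\frac{\sup|\D^rf|}{\sqrt{r!}},\qquad \|f_r\|_q\le q^{r/2}\|f_r\|_2\quad(q\ge2).
\end{equation}

A \emph{cubature of degree $r$} on $\R^d$ is a finitely supported probability measure whose moments up to degree $r$ equal those of $\gamma$. One with at most $(d+1)^r$ atoms can be computed in time $(d+1)^{O(r)}$; see Appendix~\ref{app}.

\section{Soft barriers and self-concordance of all orders}\label{sec:sc}

The function $\phi$ satisfies
\begin{equation}\label{eq:sc}
|\phi^{(q+1)}(t)|\le4\,(q-1)!\,\phi''(t)\le(q-1)!\qquad(q\ge1).
\end{equation}
To see this, note that $\phi''(z)=1/(4\cosh^2(z/2))$. For complex $z$ with $|z-t|\le1$ we have $|\cosh(z/2)|\ge e^{-1/2}\cos(1/2)\cosh(t/2)$. Hence $|\phi''(z)|\le4\phi''(t)$, and Cauchy's estimate gives \eqref{eq:sc}. So all derivatives of the Hessian of a soft barrier in a direction $v$ are controlled by the Hessian itself and by $\max_j|\ip{\nabla\ell_j}{v}|$. This is an analogue, to all orders, of the infinity-norm self-concordance of \cite{GKV}.

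\begin{definition}[Chain]
An \emph{$M$-chain} of length $\bar t$ is a recursion
\[
x_{t+1}=x_t-h\nabla V_t(x_t)+\sqrt{2h}\,g_t\qquad(0\le t<\bar t),
\]
where $h\le1$ and the soft barriers $V_t=Q_t+\sum_jw_{tj}\phi(\ell_{tj})$ satisfy
\[
h\nabla^2V_t\preceq I,\qquad|\nabla\ell_{tj}|\le M,\qquad hM\textstyle\sum_jw_{tj}\le1.
\]
At most once, between two steps, the state may also be multiplied by a matrix of operator norm at most $3$. A \emph{block of duration $\theta$} is a set of at most $\theta/h$ consecutive noise vectors $g_t$.
\end{definition}

The matrix allows for one change of coordinates. Fix the starting point and all noise outside one block of duration $\theta$. Let $v\in\R^d$ be the noise in the block, and regard $x_t$ and $u_{tj}=\ell_{tj}(x_t)$ as functions of $v$.

\begin{lemma}[Derivatives of a path]\label{lem:deriv}
There is a universal $C_1$ such that, with $\rho=C_1M\sqrt\theta$, for all $r\ge1$ and all $t,j,v$,
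\[
|\D^ru_{tj}|\le r!\,\rho^r,\qquad|\D^r(\phi'(u_{tj}))|\le2\,r!\,\rho^r.
\]
\end{lemma}

\begin{proof}
Fix $v$, and let $\omega_{tj}=hw_{tj}\phi''(u_{tj})$. For a sequence $y=(y_t)$ in $\R^n$, define the energy
\[
\mathcal E_t(y)=|y_t|^2+\sum_{s<t}\sum_j\omega_{sj}\ip{\nabla\ell_{sj}}{y_s}^2.
\]
Consider a linearized step with forcing terms $f_{tj}\in\R$:
\begin{equation}\label{eq:linear}
y_{t+1}=y_t-h\nabla^2V_t(x_t)\,y_t-\sum_j\omega_{tj}f_{tj}\nabla\ell_{tj}.
\end{equation}
Let $B$ be the matrix whose rows are those of $(h\nabla^2Q_t)^{1/2}$ followed by the vectors $\sqrt{\omega_{tj}}\nabla\ell_{tj}$. Then $B^\top B=h\nabla^2V_t(x_t)$, so $\|B\|\le1$. With $\tilde f=(0,(\sqrt{\omega_{tj}}f_{tj})_j)$, the step is $y_{t+1}=y_t-B^\top(By_t+\tilde f)$. Therefore
\[
|y_{t+1}|^2\le|y_t|^2-2\ip{By_t}{By_t+\tilde f}+|By_t+\tilde f|^2=|y_t|^2-|By_t|^2+|\tilde f|^2,
\]
which gives
\begin{equation}\label{eq:energy}
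\mathcal E_{t+1}(y)\le\mathcal E_t(y)+\sum_j\omega_{tj}f_{tj}^2.
\end{equation}
The change of coordinates multiplies the energy by at most $9$.

Let $\alpha_r$ be the supremum of $M\,\mathcal E_t(\D^rx[\Theta])^{1/2}$ over all $t$ and all tensors $\Theta\in(\R^d)^{\otimes r}$ with $|\Theta|=1$. By this definition,
\begin{equation}\label{eq:alpha}
|\D^ru_{tj}|\le\alpha_r,\qquad\sum_{t,j}\omega_{tj}\ip{\D^ru_{tj}}{\Theta}^2\le\frac{\alpha_r^2}{M^2}|\Theta|^2\quad\text{for all }\Theta.
\end{equation}

For $r=1$, the sequence $\D x_t[\Theta]$ follows \eqref{eq:linear} with $f=0$, except that $\sqrt{2h}\,\Theta_t$ is added at each step of the block. The norms of these additions sum to at most $\sqrt{2\theta}$. Hence $\alpha_1\le3M\sqrt{2\theta}$.

For $r\ge2$, Fa\`a di Bruno's formula shows that $\D^rx_t[\Theta]$ follows \eqref{eq:linear}, starting from $0$, with
\[
f_{tj}=\sum_{|\mathfrak p|\ge2}\frac{\phi^{(|\mathfrak p|+1)}(u_{tj})}{\phi''(u_{tj})}\Big\langle\bigotimes_{I\in\mathfrak p}\D^{|I|}u_{tj},\ \Theta\Big\rangle.
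\]
The sum is over partitions $\mathfrak p$ of $\{1,\dots,r\}$ with at least two parts. Fix $\mathfrak p$ and one part $I_1$. Let $\Theta_\iota$ be the slices of $\Theta$ obtained by fixing the indices outside $I_1$, so that $\sum_\iota|\Theta_\iota|^2=1$. Cauchy--Schwarz and the two bounds in \eqref{eq:alpha} give
\[
\sum_{t,j}\omega_{tj}\Big\langle\bigotimes_{I\in\mathfrak p}\D^{|I|}u_{tj},\Theta\Big\rangle^2
\le\prod_{I\ne I_1}\alpha_{|I|}^2\ \sum_\iota\sum_{t,j}\omega_{tj}\ip{\D^{|I_1|}u_{tj}}{\Theta_\iota}^2
\le\frac1{M^2}\prod_{I\in\mathfrak p}\alpha_{|I|}^2.
\]
Combining this with \eqref{eq:sc} and \eqref{eq:energy}, we obtain
\[
\alpha_r\le12\sum_{|\mathfrak p|\ge2}(|\mathfrak p|-1)!\prod_{I\in\mathfrak p}\alpha_{|I|}.
\]

Let $A_r$ solve this recursion with equality and $A_1=1$. Then $\alpha_r\le A_r\alpha_1^r$. The series $\mathcal A(z)=\sum_rA_rz^r/r!$ is the formal solution of $\mathcal A=z+12\sum_{q\ge2}\mathcal A^q/q$ with $\mathcal A(0)=0$. It converges near $0$ by the analytic implicit function theorem, so $A_r\le r!\,C^r$. This proves the first bound. For the second, Fa\`a di Bruno's formula and \eqref{eq:sc} give
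\[
|\D^r(\phi'(u_{tj}))|\le\sum_{\mathfrak p}(|\mathfrak p|-1)!\prod_{I\in\mathfrak p}\alpha_{|I|}\le2A_r\alpha_1^r.\qedhere
\]
\end{proof}

Lemma~\ref{lem:deriv} yields a polynomial approximation under Gaussian noise. Such an approximation need not hold on the atoms of a cubature. We transfer it by using the recursion.

\begin{lemma}[One block]\label{lem:block}
Let $k\ge2$ and suppose $\rho\le1/(8k)$. There is a polynomial map $p:\R^d\to\R^n$ of degree less than $k$ such that
\[
\|x_{\bar t}-p\|_{L^2(\nu)}\le15\,\bar t\,2^{-k}
\]
whenever $\nu$ is $\gamma$ or a cubature of degree $2k^2$.
\end{lemma}

\begin{proof}
Let $p_t=(x_t)_{<k}$, so that $\ell_{tj}(p_t)=(u_{tj})_{<k}$. Projecting the recursion onto degrees less than $k$ gives an identity valid for every $v$:
\[
p_{t+1}=p_t-h\nabla V_t(p_t)+\sqrt{2h}\,g_t+h\sum_jw_{tj}R_{tj}\nabla\ell_{tj},
\qquad R_{tj}=\phi'\big((u_{tj})_{<k}\big)-\big(\phi'(u_{tj})\big)_{<k}.
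\]
The steps are $1$-Lipschitz, so $|x_{\bar t}-p_{\bar t}|\le3hM\sum_{t,j}w_{tj}|R_{tj}|$ pointwise. It suffices to show that $\|R_{tj}\|_{L^2(\nu)}\le5\cdot2^{-k}$.

Drop the indices, and write $u_{<k}=u_0+z$ with $u_0=\E_\gamma u$. By \eqref{eq:hermite} and Lemma~\ref{lem:deriv},
\[
\|z\|_{L^{2k}(\nu)}=\|z\|_{L^{2k}(\gamma)}\le\sum_{r=1}^{k-1}(2k)^{r/2}\sqrt{r!}\,\rho^r\le\sum_{r\ge1}(\sqrt2\,k\rho)^r\le\frac12.
\]
Let $\mathsf T$ be the Taylor polynomial of degree $k-1$ of $\phi'(u_0+\cdot)$ at $0$. By \eqref{eq:sc}, $|\phi'(u_0+z)-\mathsf T(z)|\le|z|^k$. This difference has $L^2$ norm at most $2^{-k}$ under both $\nu$ and $\gamma$.

The function $\mathsf T(z)-(\phi'(u))_{<k}$ is a polynomial in $v$ of degree at most $k^2$, so it has the same $L^2$ norm under $\nu$ and $\gamma$. Under $\gamma$ that norm is at most
\[
2^{-k}+\|\phi'(u_{<k})-\phi'(u)\|_2+\|\phi'(u)-(\phi'(u))_{<k}\|_2\le2^{-k}+3\sqrt{k!}\,\rho^k\le4\cdot2^{-k}.\qedhere
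\]
\end{proof}

\begin{lemma}[All blocks]\label{lem:hybrid}
Let $y,y'$ be the final states of two $M$-chains that read their noise from a common collection of independent blocks, each chain reading each block at most once. Suppose that the blocks have duration $(8C_1Mk)^{-2}$. Suppose also that $H\ge2$ bounds $n$, the two lengths, the norms of the starting points, and all $|\nabla V_t(0)|$. Then replacing every Gaussian block by a cubature of degree $2k^2$ changes each first and second moment of $(y,y')$ by at most $H^C2^{-k}$.
\end{lemma}

\begin{proof}
Replace the blocks one at a time. Given the other blocks, Lemma~\ref{lem:block} approximates $(y,y')$ within $30H2^{-k}$ in $L^2$, under both laws of the current block. The approximating polynomial has the same first and second moments under the two laws. Each step satisfies $|x_{t+1}|\le|x_t|+h|\nabla V_t(0)|+\sqrt{2h}\,|g_t|$, so $(y,y')$ has $L^2$ norm at most $H^C$ at every stage of the replacement. The claim follows from Cauchy--Schwarz and a sum over the blocks.
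\end{proof}

\section{Decomposing a polytope and bounding the running time}\label{sec:tree}

In this section we prove Theorem~\ref{thm:main}. We use Theorem~\ref{thm:soft}, Theorem~\ref{thm:iso}, and the following form of the latter, which is proved in Section~\ref{sec:iso}.

\begin{lemma}\label{lem:softiso}
Let $W(x)=\sum_{i=1}^mW_i(s_i(x))$, where the $s_i$ are affine and the $W_i\ge0$ are smooth and convex. Let $\int e^{-W}d\gamma=e^{-\Delta}$, and let $c$ be the mean of $\nu\propto e^{-W}\gamma$. Then
\[
\E_\nu\ip{x-c}{\nabla W}\le C\log(2m)(1+\Delta).
\]
\end{lemma}

We first solve the problem when an approximate mean is known. Let $\PP=\{x:s_i(x)\ge0,\ i\le m\}\subseteq B(0,R)$, where the slacks $s_i$ are affine. Suppose that $\gamma(\PP)\ge e^{-\Delta}$, with $R,\Delta\ge1$. A \emph{center} of $\PP$ is an interior point $c_0$ such that
\[
|c_0|\le4\sqrt\Delta\qquad\text{and}\qquad\E_\PP s_i\le2s_i(c_0)\ \text{ for all }i.
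\]

\begin{theorem}\label{thm:centered}
Let $L\ge C_0\log(2mR\Delta)$ be an integer, where $C_0$ is a large universal constant. Given $\PP$, $R$, $\Delta$, $L$ and a center, a deterministic algorithm running in time $\exp(O(\Delta^{2/3}L^{19}))$ computes
\begin{enumerate}
\item $\gamma(\PP)$ within a factor $1\pm e^{-L/20}$, and
\item a point $\hat c$ with $|\hat c-\E_\PP x|\le1$ and $s_i(\hat c)\ge0.9\,\E_\PP s_i$ for all $i$.
\end{enumerate}
\end{theorem}

\subsection{Walls and queries}

Scale the slacks so that $s_i(c_0)=1$. We use the parameters
\begin{gather*}
\delta=L^{-4}\Delta^{-1/3},\qquad S=L/\delta,\qquad\Lambda=100L,\qquad f=e^{-L/10},\qquad\eta=e^{-L/2},\\
\Delta'=2\Delta+L^4,\qquad U=L\Delta',\qquad K=1000(n+\Delta'),\qquad D=\lceil200\,\delta U+L\rceil,\qquad\tau=L/D.
\end{gather*}
Here $f$ is the smallest slack that we resolve, $e^{-\Delta'}$ is the smallest mass that we keep, and $U$ will bound the quantity in Lemma~\ref{lem:softiso}. Note that $n\le m$, since $\PP$ is bounded. As $C_0$ is large, each of the fixed polynomials in $m,R,\Delta,L$ that occur below is at most $e^{L/100}$.

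For $z\in\PP$ and $0<\kappa<1$, a change of variables gives
\begin{equation}\label{eq:shrink}
\gamma\big(z+(1-\kappa)(\PP-z)\big)\ge(1-\kappa)^ne^{-2\kappa R^2}\gamma(\PP)\ge\big(1-\kappa(n+2R^2)\big)\gamma(\PP).
\end{equation}
Let $\PP'=\{x:f\le s_i(x)\le\Lambda\text{ for all }i\}$. By \eqref{eq:shrink} with $z=c_0$ and $\kappa=f$, together with \eqref{eq:tail},
\begin{equation}\label{eq:inner}
\gamma(\PP\setminus\PP')\le\big(f(n+2R^2)+me^{-L}\big)\gamma(\PP).
\end{equation}

For a \emph{scale} $u>0$ and a \emph{position} $\vartheta\in[-L,0]$, define the lower and upper \emph{walls}
\[
W^-_{u,\vartheta}(s)=K\phi(\vartheta-Ss/u),\qquad W^+_u(s)=K\phi\big(S(s/u-\Lambda)-L\big).
\]
Both $W^-_{u,-L}$ and $W_u^+$ are at most $Ke^{-L}$ on $[0,\Lambda u]$. As $\vartheta$ increases, the lower wall moves inward. At $\vartheta=0$ it is at least $K\log2$ for all $s\le0$.

Let $\mathcal T=\eta^3\mathbb Z\cap[f/2,2\Lambda]$, and define narrow Gaussian bumps
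\[
G_t(s)=\frac{\eta}{\sqrt{2\pi}}\exp\Big(-\frac{(s-t)^2}{2\eta^4}\Big).
\]
Let $\psi:\R\to(0,1]$ be $(1/\eta)$-Lipschitz. To \emph{query facet $i$ with $\psi$} is to replace a function $F$ by the following outcomes:
\begin{itemize}
\item the \emph{pass} $F\cdot\psi(s_i)$;
\item for each $t\in\mathcal T$, the \emph{pin} $F\cdot(1-\psi(t))\,G_t(s_i)$.
\end{itemize}
Write $\Pi_\psi=\sum_{t\in\mathcal T}(1-\psi(t))G_t$. Summing over the whole lattice $\eta^3\mathbb Z$ and comparing with integrals gives $|\sum_tG_t(s)-1|\le\eta$ and $\sum_t|t-s|G_t(s)\le C\eta^2$. Lattice points at distance at least $f/8$ from $s$ contribute less than $\eta$ to the first sum. Therefore
\begin{equation}\label{eq:query}
\psi+\Pi_\psi\le1+C\eta\ \text{ on }\R,\qquad\psi+\Pi_\psi\ge1-C\eta\ \text{ on }[f,\Lambda].
\end{equation}

\subsection{The tree}

Each node carries a function $F=\beta e^{-W}$. Here $\beta\in[0,1]$, and $W$ is a sum of walls and of the quadratic terms created by pins. The \emph{mass} of the node is $\int F\,d\gamma$. Its \emph{distribution} is proportional to $e^{-V}$, where $V=|x|^2/2+W$.

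Each facet has a current scale $u_i$ and position $\vartheta_i$, and $W$ includes the terms $W^-_{u_i,\vartheta_i}(s_i)$ and $W^+_{u_i}(s_i)$. A facet is \emph{active} if it has not been pinned and $\vartheta_i<0$. At the root, $\beta=1$, all $u_i=1$, all $\vartheta_i=-L$, and $W$ has no other terms. A node is processed as follows.

\begin{enumerate}
\item Discard the node if it has $2LD$ pins, or if some $u_i<f/(2\Lambda)$.

\item Estimate $\min V$ within $1/2$, and discard the node if the estimate exceeds $K/10+1/2$. Otherwise use Theorem~\ref{thm:soft} to compute $\log\int e^{-W}d\gamma$ and the mean slacks $b_i=\E s_i$ within $\eta$. Discard the node if the computed logarithm is below $-\Delta'-1/2$.

\item If no facet is active, the node is a \emph{leaf}.

\item \emph{Rescale.} Suppose that some active facet $i$ has computed mean slack below $u_i$. Query the first such facet with
\[
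\psi=\exp\big(-W^-_{u_i/2,-L}-W^+_{u_i/2}\big).
\]
The outcomes are the children of the node. In the pass, halve $u_i$ and reset $\vartheta_i$ to $-L$. The old walls remain in $W$.

\item \emph{Sweep.} Otherwise query the active facets in order with
\[
\psi_i=\exp\big(W^-_{u_i,\vartheta_i}-W^-_{u_i,\vartheta_i+\tau}\big).
\]
A pass increases $\vartheta_i$ by $\tau$ and continues to the next facet. A pin ends the sweep and is a child of the node. The one remaining child passes every query; we call it a \emph{complete sweep}.
\end{enumerate}

All these functions $\psi$ have Lipschitz constant $O(KS\Lambda/f)\le1/\eta$. The next lemma justifies the call to Theorem~\ref{thm:soft}. Choose coordinates $x=c_0+Ty$ in which
\[
\tfrac12|y|^2\le\sum_i(s_i-1)^2\le|y|^2.
\]
The unit $y$-ball lies in $\PP$, so $\|T\|\le2R$.

\begin{lemma}[Nodes are soft]\label{lem:nodes}
Suppose that a node survives Step 1 and has $\min V\le K/10+1$. In the coordinates $y$, the function $V$ is a soft barrier of size $e^{O(L)}$ and sharpness $2\Lambda S$. On its core, $-\delta u_i\le s_i\le(\Lambda+\delta)u_i$ for all $i$. If the node is a leaf, its distribution gives probability at most $e^{-L}$ to the complement of $\PP$.
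\end{lemma}

\begin{proof}
On the core, $V\le K/2<K\log2$. All terms of $V$ are nonnegative, so the argument of $\phi$ in every wall is negative. The two current walls of facet $i$ then give the stated range of $s_i$. Every wall of that facet has scale at least $u_i$, so its argument varies by at most $2\Lambda S$. The same range gives $|y|\le4\Lambda\sqrt m$ on the core. Each facet goes through at most $L$ scales, so there are at most $2mL$ walls, and all coefficients are $e^{O(L)}$.

At a leaf, each facet is either pinned at some $t\ge f/2$ or has position $0$. In both cases $s_i\le0$ implies $V\ge K\log2$. Lemma~\ref{lem:virial} gives the last claim.
\end{proof}

\subsection{Bounding the number of pins}

\begin{lemma}[Pins are rare]\label{lem:rare}
The children created by pins carry at most a fraction $C\eta$ of the mass of a node in a rescale, and at most a fraction $1/10$ in a sweep.
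\end{lemma}

\begin{proof}
Expectations are taken under the distribution of the node.

In a rescale, $b_i\le2u_i$. The core has probability at least $0.9$ by Lemma~\ref{lem:virial}, and $s_i\ge-u_i$ there. So \eqref{eq:tail} gives $\Pr[s_i\ge\Lambda u_i/4]\le e^{-L}$. For $0\le t\le\Lambda u_i/2$ we have $1-\psi(t)\le2Ke^{-L}\le\eta$. Hence $\Pi_\psi(s)\le C\eta$ for $s\le\Lambda u_i/4$, and $\E\,\Pi_\psi(s_i)\le C\eta$.

In a sweep, every active facet has $b_i\ge u_i/2$. Let $c$ be the mean. The node survived Step 2, so $\int e^{-W}d\gamma\ge e^{-\Delta'-1}$. Lemma~\ref{lem:softiso} gives
\[
\E\ip{x-c}{\nabla W}\le U.
\]
Each convex term $g$ of $W$ contributes $\E\ip{x-c}{\nabla g}\ge\E g-g(c)\ge0$ to the left side. We keep only the current lower walls of the active facets. Writing $\chi_i=K\phi'(\vartheta_i-Ss_i/u_i)$, we get
\[
\sum_{i\text{ active}}\E\Big[\chi_i\,S\,\frac{b_i-s_i}{u_i}\Big]\le U.
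\]
Now $(b_i-s_i)/u_i\ge\frac14-(s_i/u_i-\frac14)_+$. Also $\chi_i\le Ke^{-Ss_i/u_i}$, which implies $\chi_iS(s_i/u_i-\frac14)_+\le Ke^{-S/4}$. Therefore
\[
\sum_{i\text{ active}}\E\chi_i\le\frac4S\big(U+mKe^{-S/4}\big)\le\frac{5U}S.
\]
Since $\tau\le1$ and $\phi'(t+\tau)\le e^\tau\phi'(t)$, we have $1-\psi_i(s_i)\le3\tau\chi_i$. By \eqref{eq:query}, the fraction of mass that is pinned is at most
\[
\frac{15\tau U}{S}+Cm\eta=\frac{15\,\delta U}{D}+Cm\eta\le\frac1{10}.\qedhere
\]
\end{proof}

\begin{lemma}[Size and discarded mass]\label{lem:size}
The tree has depth at most $mL+LD+m$ and has $\exp(O(\Delta^{2/3}+L^3))$ nodes. The sum of $\int_{\PP'}F\,d\gamma$ over all discarded nodes is at most $2\eta\,\gamma(\PP)$.
\end{lemma}

\begin{proof}
Each facet goes through at most $L$ scales and advances at most $D$ times at each. A facet that is active in the last complete sweep on a path has advanced in all of them. So a path has at most $LD$ complete sweeps. It also has at most $mL$ rescale passes and at most $m$ pins. This bounds the depth.

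A node is determined by its depth and by the time, facet and value of each of its at most $2LD$ pins. The logarithm of the number of nodes is thus
\[
O(L^2D)=O\big(\Delta'\Delta^{-1/3}/L+L^3\big).
\]
This is $O(\Delta^{2/3}+L^3)$. It is also at most $\Delta'/4$, because $L$ is large.

A node discarded for a small scale has $W\ge K\log2$ on $\PP'$, because of its upper wall. A node with $\min V\ge K/10$ has $e^{-V}\le e^{-K/20}e^{-|x|^2/4}$, so its mass is at most $2^{n/2}e^{-K/20}$. Hence every node discarded for a reason other than its number of pins has $\int_{\PP'}F\,d\gamma\le e^{-\Delta'}$. Together these nodes contribute at most $e^{-3\Delta'/4}\le\eta\,\gamma(\PP)$.

For the remaining discarded nodes, we first bound the mass of the root. Outside $c_0+(1+2\delta)(\PP-c_0)$, the root has $W\ge K$. The function $t\mapsto\log\gamma(c_0+t(\PP-c_0))$ is concave by the Pr\'ekopa--Leindler inequality. By Theorem~\ref{thm:iso}, its derivative at $1$ is at most $U$. So the root has mass at most
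\[
e^{2\delta U}\gamma(\PP)+e^{-K}\le2e^{2\delta U}\gamma(\PP).
\]

Give a node with $p$ pins and $q$ complete sweeps a weight equal to $2^{p-q}$ times its mass. By Lemma~\ref{lem:rare}, the total weight of its children is at most its own weight times $\frac12+\frac2{10}$ in a sweep, and times $1+C\eta$ in a rescale. By the depth bound, the terminal nodes have total weight at most twice the mass of the root. A node with $2LD$ pins has $p-q\ge LD$. Such nodes therefore have total mass at most
\[
4\cdot2^{-LD}e^{2\delta U}\gamma(\PP)\le\eta\,\gamma(\PP).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centered}]
Let $\bar F$ be the sum of $F$ over the leaves. We output the total mass and the mean of the measure $\bar F\gamma$, using Theorem~\ref{thm:soft} at each leaf. The sharpness is $2\Lambda S=O(L^6\Delta^{1/3})$, so Lemmas~\ref{lem:nodes} and~\ref{lem:size} give the running time.

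By \eqref{eq:query}, the children of a node $F$ sum to at most $(1+Cm\eta)F$ everywhere, and to at least $(1-Cm\eta)F$ on $\PP'$. The root is at most $1$ everywhere and at least $1-\eta$ on $\PP'$. Hence the sum of $F$ over all leaves and discarded nodes is at most $1+e^{-L/3}$ everywhere, and at least $1-e^{-L/3}$ on $\PP'$. Combining this with \eqref{eq:inner}, Lemma~\ref{lem:size} and the last claim of Lemma~\ref{lem:nodes} gives
\[
\int|\bar F-\mathbf 1_\PP|\,d\gamma\le e^{-L/12}\gamma(\PP).
\]
This proves the first guarantee.

By Lemmas~\ref{lem:1d} and~\ref{lem:nodes}, $\E|y|^2\le e^{L/100}$ under $\gamma_\PP$ and under the distribution of every leaf. Cauchy--Schwarz then shows that the computed mean is within $e^{-L/30}$ of the true mean in the coordinates $y$. Finally, $\|T\|\le2R$, and \eqref{eq:shrink} gives $\E_\PP s_i\ge1/(4(n+2R^2))$. The second guarantee follows.
\end{proof}

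\subsection{Finding a center}

We use the fact that the mean $c$ of $\gamma_\QQ$ satisfies
\begin{equation}\label{eq:mean}
|c|^2\le2\log(1/\gamma(\QQ)).
\end{equation}
Indeed, $e^{|c|^2}\le\E_\QQ e^{\ip cx}\le e^{|c|^2/2}/\gamma(\QQ)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a guess $\Delta\ge1$. We describe a procedure that either approximates $\gamma(\PP)$ or correctly reports that $\gamma(\PP)\le4e^{-\Delta}$. The theorem follows by doubling the guess until the procedure succeeds.

Let $\mathcal B$ be a cube centered at $0$, of side $O(\sqrt{\Delta+\log(n/\epsilon)})$, whose complement has measure at most $\epsilon e^{-\Delta}/10$. Let $R\ge1$ bound its circumradius. By linear programming, find an interior point $z$ of $\PP\cap\mathcal B$. If there is none, report that $\gamma(\PP)$ is small. Define
\[
\PP_j=\mathcal B\cap\big(z+\lambda_j(\PP-z)\big),\qquad\lambda_{j+1}=\max\{1,(1-\kappa)\lambda_j\},\qquad\kappa=\frac1{10(n+2R^2)}.
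\]
Take $\lambda_0$, of polynomial bit length, so large that $\PP_0=\mathcal B$. Then $0$ is a center of $\PP_0$. After $O(\kappa^{-1}\log\lambda_0)$ stages we reach $\PP\cap\mathcal B$.

At stage $j$ we apply Theorem~\ref{thm:centered} to $\PP_j$, with $L=\lceil C\log(mn\Delta/\epsilon)\rceil$. If the computed measure is below $2e^{-\Delta}$, we report that $\gamma(\PP)\le4e^{-\Delta}$. Otherwise, if $\lambda_j=1$, the computed measure is the desired approximation.

In the remaining case we need a center of $\PP_{j+1}$. Let $g$ be the homothety about $z$ with ratio $\lambda_{j+1}/\lambda_j$. It maps $\PP_j$ into $\PP_{j+1}\subseteq\PP_j$. By \eqref{eq:shrink},
\[
\gamma(\PP_{j+1})\ge0.9\,\gamma(\PP_j)\ge e^{-\Delta}.
\]
Write $s_i^j$ for the slacks of $\PP_j$, with normals that do not depend on $j$. Let $\hat c$ be the point computed for $\PP_j$. Then
\[
\E_{\PP_{j+1}}s_i^{j+1}\le\frac{\E_{\PP_j}s_i^j}{0.9}\le\frac{s_i^j(\hat c)}{0.81}\le\frac{s_i^{j+1}(g(\hat c))}{0.81(1-\kappa)}\le2s_i^{j+1}(g(\hat c)).
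\]
By \eqref{eq:mean}, $|g(\hat c)|\le\sqrt{2\Delta}+1+2\kappa R\le4\sqrt\Delta$. So $g(\hat c)$ is a center of $\PP_{j+1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:additive}]
Run the procedure above with the single guess $\Delta=\lceil\log(4/\epsilon)\rceil$. Output $0$ if it reports that the measure is small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
In polynomial time we either detect that the volume is $0$ or find an affine map after which $B(0,1)\subseteq\PP\subseteq B(0,2n^2)$ \cite{GLS}. For $r=\epsilon/(4n^2)$,
\[
\gamma(r\PP)=(1\pm\epsilon/4)(2\pi)^{-n/2}r^n\vol(\PP),\qquad\log(1/\gamma(r\PP))=O(n\log(n/\epsilon)).
\]
Apply Theorem~\ref{thm:main} to $r\PP$ with accuracy $\epsilon/4$.
\end{proof}

\section{Stability of Langevin paths}\label{sec:stability}

We now prove Theorem~\ref{thm:soft}. In the first two lemmas, $V$ is convex, each of its derivatives of order at least two is bounded, and $\pi\propto e^{-V}$ has $\Cov\,\pi\preceq72I$. Fix $T\ge1$ and define
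\[
d(x,y)=\big(\E|X_T^x-X_T^y|^2\big)^{1/2},\qquad\mathsf e(x)=\big(\E_{y\sim\pi}\,d(x,y)^2\big)^{1/2}.
\]
Then $|\mathsf e(x)-\mathsf e(y)|\le d(x,y)\le\mathsf e(x)+\mathsf e(y)$. The law of $X_T^x$ is within $\mathsf e(x)$ of $\pi$ in the Wasserstein distance $W_2$. We call $x$ a \emph{good start} if $\mathsf e(x)\le1$.

\subsection{Good starts}

\begin{lemma}[Typical starts are forgotten]\label{lem:forget}
We have $\|\mathsf e\|_{L^{14}(\pi)}\le Cn\exp\big(-T/(C\log2n)\big)$.
\end{lemma}

\begin{proof}
Let $H=\nabla^2V$, and let $c$ be the mean of $\pi$. Let $C_P$ be its Poincar\'e constant, so that $\|\Cov\,\pi\|\le C_P\le C\log2n$. For a vector field $Y$ that is bounded together with its derivatives, put $\mathrm{div}_\pi Y=\mathrm{div}\,Y-\ip{\nabla V}{Y}$. Integration by parts gives
\[
\E_\pi Y=-\E_\pi[(x-c)\,\mathrm{div}_\pi Y],\qquad\E_\pi(\mathrm{div}_\pi Y)^2=\E_\pi\big[\tr((\nabla Y)^2)+Y^\top HY\big].
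\]
Hence $|\E_\pi Y|^2\le C_P\,\E_\pi[|\nabla Y|^2+Y^\top HY]$. Adding the Poincar\'e inequality for the coordinates of $Y$, we obtain
\begin{equation}\label{eq:gap}
\E_\pi|Y|^2\le2C_P\,\E_\pi\big[|\nabla Y|^2+Y^\top HY\big].
\end{equation}

The Jacobian $J_t$ of $x\mapsto X_t^x$ solves $\dot J_t=-H(X^x_t)J_t$. Let $\Phi_t(x)=\E[J_t^\top J_t]$. This symmetric matrix field is bounded, as are its derivatives. By the Markov property it solves
\[
\partial_t\Phi=\mathcal L\Phi-H\Phi-\Phi H,\qquad\Phi_0=I,
\]
where $\mathcal L$ is the generator of \eqref{eq:langevin}. Applying \eqref{eq:gap} to the columns of $\Phi$ gives
\[
\frac12\frac d{dt}\E_\pi|\Phi|^2=-\E_\pi\big[|\nabla\Phi|^2+2\,\tr(\Phi H\Phi)\big]\le-\frac{\E_\pi|\Phi|^2}{2C_P}.
\]
Therefore $\E_\pi\tr\,\Phi_T\le ne^{-T/(2C_P)}$. For each fixed Brownian path, apply the Poincar\'e inequality to $x\mapsto X_T^x$. Averaging over the path gives
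\[
\|\mathsf e\|_2^2\le2C_P\,n\,e^{-T/(2C_P)}.
\]
Finally, $\mathsf e(x)\le|x-c|+\sqrt{72n}$, so $\|\mathsf e\|_{26}\le C\sqrt n$ by Lemma~\ref{lem:1d}. The claim follows from $\|\mathsf e\|_{14}^{14}\le\|\mathsf e\|_2\|\mathsf e\|_{26}^{13}$.
\end{proof}

The next lemma shows that constant accuracy suffices in the definition of a good start. This prevents errors from accumulating during cooling.

\begin{lemma}[Good starts become warm]\label{lem:warm}
If $x$ is a good start, then $\E f(X_{2T}^x)\le100\,\|f\|_{L^7(\pi)}$ for every $f\ge0$.
\end{lemma}

\begin{proof}
Let $\pi(A)=a>0$, and let $A'=\{z:\Pr[X_T^z\in A]\le4a\}$. By stationarity and Markov's inequality, $\pi(A')\ge3/4$. Since $\mathsf e(x)\le1$, the point $X_T^x$ is within distance $2$ of $A'$ with probability at least $1/2$. Parts 2 and 3 of Lemma~\ref{lem:langevin} give, for every $r\ge0$,
\[
\Pr[X_{2T}^x\in A]\le e^{-r^2/(4T)}+2\sqrt a\,e^{(r+2)^2/(4T)}\le e^{-r^2/(4T)}+2e^2\sqrt a\,e^{r^2/(2T)}.
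\]
Choosing $e^{-r^2/(4T)}=a^{1/6}$ bounds this by $16a^{1/6}$. If $\|f\|_7=1$, then $\pi(f>t)\le t^{-7}$. Hence $\E f(X_{2T}^x)\le1+16\int_1^\infty t^{-7/6}dt=97$.
\end{proof}

\subsection{Deterministic Gaussian cooling}

\begin{proof}[Proof of Theorem~\ref{thm:soft}]
We may assume that $N$ is large and that $M\le N^C$. By convex optimization, find $x_0$ with $V(x_0)\le\min V+1$. Let
\[
V_\lambda=V+\frac\lambda2|x-x_0|^2,\qquad Z_\lambda=\int e^{-V_\lambda},\qquad G(\lambda)=-\frac d{d\lambda}\log Z_\lambda=\frac12\E_\lambda|x-x_0|^2,
\]
where $\E_\lambda$ is expectation under $e^{-V_\lambda}/Z_\lambda$. The function $G$ is decreasing.

We have $V\le V_\lambda$ and $\min V_\lambda\le\min V+1$. By Lemma~\ref{lem:virial}, $\lambda G(\lambda)\le n+1$, and the core of $V$ has probability at least $0.9$ for every $\lambda\ge0$. Lemma~\ref{lem:1d} then gives
\begin{equation}\label{eq:confined}
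G(\lambda)\le CnN^2,\qquad\Var_\lambda(\ell)\le M^2/0.81\quad\text{for each affine function }\ell\text{ in }V.
\end{equation}

\paragraph{The schedule.}
Let $\kappa=N^{-4}$ and $\lambda_{j+1}=\lambda_j/(1+\kappa)$. We start at $\lambda_0=N^C$ and stop below $N^{-C}$, after $O(\kappa^{-1}\log N)$ stages. Let $\pi_j\propto e^{-V_{\lambda_j}}$. For a large enough constant $C$,
\[
\log Z_{\lambda_0}=-V(x_0)+\frac n2\log(2\pi/\lambda_0)\pm N^{-2}.
\]
At the last stage, the logarithm of the integral and the mean are within $N^{-2}$ of their values at $\lambda=0$. In between,
\[
\kappa\lambda_{j+1}G(\lambda_j)\le\log(Z_{\lambda_{j+1}}/Z_{\lambda_j})\le\kappa\lambda_{j+1}G(\lambda_{j+1})\le\kappa(n+1).
\]
Summation by parts shows that the sums over $j$ of the lower and upper estimates differ by $O(\kappa n\log N)$. So it suffices to compute the first two moments of every $\pi_j$ to accuracy $N^{-C}$.

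The same display gives $\pi_j\le1.01\,\pi_{j+1}$ pointwise. Consequently
\[
\Cov\,\pi_j\preceq1.01\,\Cov\,\pi_{j+1},\qquad\Cov\,\pi_{j+1}\preceq36\,\Cov\,\pi_j.
\]
For the second bound, take a linear form with standard deviation $\sigma$ under $\pi_j$. By Chebyshev's inequality it lies in an interval of length $4\sigma$ with $\pi_{j+1}$-probability at least $0.74$, and Lemma~\ref{lem:1d} applies. All these covariances lie between $N^{-C}I$ and $N^CI$, by the Cram\'er--Rao inequality and \eqref{eq:confined}.

\paragraph{The invariant.}
At stage $j$ we hold a matrix $\Sigma_j$ with
\[
\tfrac1{72}\Cov\,\pi_j\preceq\Sigma_j\preceq3\,\Cov\,\pi_j,
\]
and we run the dynamics for $\pi_j$ in the coordinates $\Sigma_j^{-1/2}(x-x_0)$. Write $d_j$ and $\mathsf e_j$ for the corresponding functions. We also hold a good start $z_j$ of norm at most $N^{C_2}$, where $C_2$ is a fixed large constant. At stage $0$ we take $\Sigma_0=I/\lambda_0$ and $z_0=0$. The Hessian then lies between $I$ and $2I$, so $\mathsf e_0(z_0)\le e^{-T}\sqrt{2n+2}\le1$ for the $T$ chosen next.

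\paragraph{Computing expectations.}
Choose, in this order and with sufficiently large constants,
\[
T=C\log^2N,\qquad h=N^{-C},\qquad k=\lceil C\log N\rceil.
\]
By Lemma~\ref{lem:forget}, $\|\mathsf e_j\|_{L^{14}(\pi_j)}$ is smaller than any prescribed power of $1/N$. By \eqref{eq:confined}, the affine functions in $V$ have gradients of norm at most $2M$ in the coordinates of stage $j$. So the Euler scheme is a $2M$-chain.

By Lemmas~\ref{lem:hybrid} and~\ref{lem:euler}, we can compute first and second moments of the endpoints of one or two paths of duration at most $3T$, to any prescribed accuracy $N^{-C}$, by enumerating cubature noise. There are $O(TM^2k^2)$ blocks. Each has dimension at most $N^C$, and hence $\exp(O(\log^3N))$ atoms. One enumeration therefore takes time $\exp(O(M^2\log^7N))$.

By Lemma~\ref{lem:warm}, the squared $W_2$ distance between the law of $X_{3T}^{z_j}$ and $\pi_j$ is at most
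\[
\E\,\mathsf e_j(X_{2T}^{z_j})^2\le100\,\|\mathsf e_j\|_{L^{14}(\pi_j)}^2.
\]
So one enumeration gives the required moments of $\pi_j$. Let $\Sigma_{j+1}$ be the computed covariance. It is within a factor $2$ of $\Cov\,\pi_j$, so it satisfies the invariant at stage $j+1$. The change of coordinates from stage $j$ to stage $j+1$ has norm at most $\sqrt6<3$.

\paragraph{The next good start.}
Run the Euler scheme of stage $j$ from $z_j$ for time $2T$ with cubature noise. Express the endpoints in the coordinates of stage $j+1$. This gives a finite distribution of \emph{candidates} $z$.

For the exact diffusion, Lemma~\ref{lem:warm} and $\pi_j\le1.01\,\pi_{j+1}$ show that $\E\,\mathsf e_{j+1}(z)^2\le10^{-4}$. They also bound $\E|z|^2$ by a power of $N$ that does not depend on $C_2$. Both quantities are second moments of endpoints. For $\E\,\mathsf e_{j+1}(z)^2$, one path follows stage $j$ for time $2T$, changes coordinates, and follows stage $j+1$ for time $T$. The other path starts from an independent sample of $\pi_{j+1}$ and shares the last $T$ units of noise. Lemmas~\ref{lem:hybrid} and~\ref{lem:euler}, averaged over this sample, transfer both bounds to the candidates, with additive error $10^{-4}$.

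By Markov's inequality, the candidates with $|z|\le N^{C_2}$ and $\mathsf e_{j+1}(z)\le0.1$ have total probability at least $0.8$. Keep only the candidates with $|z|\le N^{C_2}$, and compute $d_{j+1}$ for every pair of them to within $0.01$. Choose $z_{j+1}$ among them so that the candidates at computed distance at most $0.3$ from it have probability greater than $1/2$.

Such a choice exists, because any kept candidate with $\mathsf e_{j+1}\le0.1$ qualifies. Conversely, any qualifying point is within distance $0.31$ of a candidate with $\mathsf e_{j+1}\le0.1$, so it is a good start. This restores the invariant in time $\exp(O(M^2\log^7N))$, and there are only polynomially many stages.
\end{proof}

\section{Reverse isoperimetry}\label{sec:iso}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $\mathcal V$ be the derivative in the statement. A change of variables gives
\begin{equation}\label{eq:V}
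\mathcal V=\E_\QQ[n-\ip x{x-c}].
\end{equation}
By the divergence theorem, this is the flux of the field $x-c$ through $\partial\QQ$, weighted by the density of $\gamma_\QQ$. We compare $x-c$ with a field whose divergence is much smaller than $n$.

Let $t=1/(100\log4m)$. Let $\Pi$ be the nearest-point map onto the smaller polytope $c+(1-t)(\QQ-c)$, and let $\xi(x)=x-\Pi x$. The field $\xi$ is piecewise affine. For almost every $x$, its Jacobian is the orthogonal projection $P_x$ onto the span of the normals of the constraints that are tight at $\Pi x$. This span contains $\xi(x)$. Let $k(x)$ be its dimension, so that $\mathrm{div}\,\xi=k$.

If $x$ lies on a facet of $\QQ$ with outer normal $u$, then $\ip u{\Pi x-c}\le(1-t)\ip u{x-c}$. Hence $\ip u\xi\ge t\ip u{x-c}$, and the divergence theorem gives
\begin{equation}\label{eq:flux}
t\,\mathcal V\le\E_\QQ[k-\ip x\xi].
\end{equation}

We next bound $\xi$. For $x\in\QQ$, the point $x-t(x-c)$ lies in the smaller polytope. So $\ip\xi{x-t(x-c)-\Pi x}\le0$, that is, $|\xi|^2\le t\ip\xi{x-c}$. Thus $|\xi|\le t|P_x(x-c)|$, which implies
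\begin{equation}\label{eq:xi}
|\ip x\xi|+\tfrac12|\xi|^2\le3t\big(|P_xx|^2+|c|^2\big).
\end{equation}
At most $m^k$ subspaces of dimension $k$ are spanned by normals. The projection $P$ onto each of them satisfies $\E_\gamma e^{|Px|^2/4}=2^{k/2}$. Therefore
\[
\E_\QQ\Big[e^{|P_xx|^2/4}(4m)^{-k(x)}\Big]\le e^\Delta\sum_{k\ge0}(\sqrt2/4)^k\le2e^\Delta.
\]
By Jensen's inequality, $\E_\QQ|P_xx|^2\le4\log(4m)\,\E_\QQ k+4(\Delta+1)$. Substituting into \eqref{eq:xi}, and writing $E=1+\Delta+|c|^2$, we get
\begin{equation}\label{eq:cost}
\E_\QQ\big[|\ip x\xi|+\tfrac12|\xi|^2\big]\le0.12\,\E_\QQ k+E.
\end{equation}

It remains to bound $\E_\QQ k$. The field $\xi$ is the gradient of a convex function, so $x\mapsto x+\xi(x)$ is injective. Its Jacobian determinant is $2^k$. The image of $\QQ$ has Gaussian measure at most $1$, so
\[
e^{-\Delta}\,\E_\QQ\Big[2^ke^{-\ip x\xi-|\xi|^2/2}\Big]\le1.
\]
Jensen's inequality and \eqref{eq:cost} give $(\log2-0.12)\,\E_\QQ k\le\Delta+E$. Hence $\E_\QQ k\le4E$. Now \eqref{eq:flux} and \eqref{eq:cost} yield $\mathcal V\le6E/t$.
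\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:softiso}]
By Lemma~\ref{lem:virial}, applied to $|x|^2/2+W$, the left side equals $n-\tr\,\Cov\,\nu$.

Let $\omega_1,\dots,\omega_m$ be independent standard exponential variables, and let
\[
\QQ_\omega=\{x:W_i(s_i(x))\le\omega_i\text{ for all }i\}.
\]
This is an intersection of at most $2m$ halfspaces, and $\Pr_\omega[x\in\QQ_\omega]=e^{-W(x)}$. So $\nu$ is a mixture of the measures $\gamma_{\QQ_\omega}$, in which the law of $\omega$ is reweighted by $e^\Delta\gamma(\QQ_\omega)$.

Write $\E^*$ for the reweighted expectation, and let $\Delta_\omega=\log(1/\gamma(\QQ_\omega))$. Then $\E^*e^{\Delta_\omega}\le e^\Delta$, so $\E^*\Delta_\omega\le\Delta$. Apply Theorem~\ref{thm:iso} to $\QQ_\omega$ at the mean of $\gamma_{\QQ_\omega}$. By \eqref{eq:mean} and \eqref{eq:V},
\[
n-\tr\,\Cov\,\gamma_{\QQ_\omega}\le C\log(2m)(1+\Delta_\omega).
\]
The covariance of a mixture dominates the average covariance of its components. Taking $\E^*$ completes the proof.
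\end{proof}

\appendix
\section{Remaining Proofs}\label{app}

\subsection{Constructing a cubature}

In one dimension, start from Gauss--Hermite quadrature with $r+1$ nodes, which has positive weights. Round the nodes to $\poly(r)$ bits and solve the Vandermonde system for the moments of degrees $0,\dots,r$. The new weights are rational and remain positive.

For higher dimensions, add one coordinate at a time by taking the product with this rule. After each product, use linear programming to replace the weights by a basic feasible solution of the moment equations. There are at most $(d+1)^r$ equations, so at most that many atoms remain. By Cramer's rule, the weights have bit length $(d+1)^{O(r)}$.

\subsection{Discretization}

\begin{lemma}\label{lem:euler}
Let $0\preceq\nabla^2V\preceq\beta I$, let $x^*$ minimize $V$, and let $h\le1/\beta$ divide $T$. Drive \eqref{eq:euler} by the increments of the Brownian motion in \eqref{eq:langevin}, starting both at $x$. Then
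\[
\|X_T^x-x_{T/h}\|_{L^2}\le T\beta\Big(h\beta\big(|x-x^*|+\sqrt{2nT}\big)+\sqrt{2nh}\Big).
\]
\end{lemma}

\begin{proof}
It\^o's formula and convexity give $\E|X_s-x^*|^2\le|x-x^*|^2+2ns$. So the expression in large parentheses bounds $\|X_s-X_{th}\|_{L^2}$ for $th\le s\le(t+1)h$. The points $X_{th}$ satisfy \eqref{eq:euler} up to the error
\[
\int_{th}^{(t+1)h}\big(\nabla V(X_{th})-\nabla V(X_s)\big)\,ds.
\]
Its $L^2$ norm is at most $h\beta$ times that expression. The steps are $1$-Lipschitz, so these errors add.
\end{proof}

\subsection{Finite precision}

The moment identities of the cubatures hold exactly in rational arithmetic. All other real numbers may be approximated.

In Section~\ref{sec:stability}, the Euler steps are $1$-Lipschitz, so rounding errors add along a path and $\poly(N)$ bits suffice. The invariant on $\Sigma_j$ and $z_j$ is restored with constant slack at every stage, so these errors do not pass from one stage to the next.

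In Section~\ref{sec:tree}, a node is stored by its list of scales, positions and pins. Its coefficients can then be evaluated to any precision, and every test in the algorithm is made on an approximation with the stated tolerance. The bit length of the input enters only through linear programming, the coordinates $y$, and the number of polytopes $\PP_j$. After the change to the coordinates $y$, the coefficients can be rounded to $e^{O(L)}$ bits. The computed centers can be rounded to polynomially many bits, since the inequalities defining a center hold with slack. The input length therefore contributes only a polynomial factor to the running time.

\end{document}
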